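\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\R}{\mathbb R}
\newcommand{\bS}{\mathbb S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\sn}{\mathring\nabla}
\newcommand{\fd}{\mathfrak d}

\title[Growing modes of black strings and black branes]{The Gregory--Laflamme mode is the only growing mode\\ of black strings and black branes}
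\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the growing Kaluza--Klein modes of the linearized Einstein vacuum equations on the product of a Schwarzschild black hole, of any dimension at least four, with a Euclidean space. There is a critical wave number $k_*$ such that, modulo gauge, a wave vector with $0<|k|<k_*$ carries exactly one growing mode, the spherically symmetric Gregory--Laflamme mode, and a wave vector with $|k|\geq k_*$ carries none. This gives the sharp threshold for mode stability of compactified black strings and branes. No symmetry of the perturbation is assumed, and no numerical input is used.

The main obstacle is that the nonspherical perturbations obey a coupled system. We control it through a Darboux factorization of the Euclidean Lichnerowicz operator, built from zero modes generated by the diffeomorphism group. A second Darboux transform counts the spherical modes.
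\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
A \emph{black brane} is the product of a Schwarzschild black hole with $\R^p$. For $p=1$ it is called a \emph{black string}. Gregory and Laflamme \cite{GL} discovered that these vacuum spacetimes are unstable to spherically symmetric perturbations of long wavelength. It has been expected since then that this is the only instability, so that it disappears once the flat directions are compactified on a small enough torus. In this paper we prove this at the level of modes, in all dimensions.

Our starting point is a device from the work of Oh and Shahshahani \cite{OS} on the catenoid. There the translation symmetry produces slowly decaying zero modes in the first spherical harmonics, which are removed by a Darboux transform. Black branes have the same feature. We show that a matrix version of the transform factorizes the relevant operator in every nonspherical scalar-type harmonic.

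\subsection{Stability problems for black strings and black branes}
The growing mode in \cite{GL} was found numerically. Hovdebo and Myers \cite{HM} reduced the spherical perturbations to one Schr\"odinger equation. Collingbourne \cite{Col} proved that the five-dimensional string has a growing mode for an explicit interval of wave numbers. Hollands and Wald \cite{HW} showed that perturbations of sufficiently long wavelength can have negative canonical energy, and Prabhu and Wald \cite{PW} related negative energy to exponential growth.

Much less is known in the direction of stability. Perturbations that are constant along the brane reduce to gravitational, electromagnetic and scalar perturbations of the black hole itself; see Ishibashi and Kodama \cite{IK}. For the other perturbations the closest work is that of Kudoh \cite{Kud}, who examined the tensor, vector and scalar types and found no further instability. The nonspherical equations of scalar type do not decouple, and for them his conclusion rests on a numerical search. The same equations describe a massive spin-2 field on Schwarzschild, whose spectrum was computed numerically in \cite{BCP}; see also \cite{BF}. To our knowledge there has been no proof, in any dimension, that a sufficiently short black string is mode stable.

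\subsection{The black brane and its Euclidean section}
Fix $n\geq2$ and $p\geq1$, and normalize the horizon radius to one. Let $\sigma$ be the round metric on $\bS^n$ and set
\[
s=r^{1-n},\qquad f=1-s,\qquad N=\sqrt f,\qquad \kappa=\tfrac{n-1}{2}.
\]
The black brane metric is
\[
g=-f\,dt^2+f^{-1}dr^2+r^2\sigma+g_{\R^p}=-f\,dv^2+2\,dv\,dr+r^2\sigma+g_{\R^p},
\]
where $v=t+r_*$ and $dr_*=dr/f$. The second form is smooth up to the future horizon $\{r=1\}$. We write $\Sigma=\{t=0,\ r>1\}$, and $\cX=\bS^n\times\R^p$ for the surfaces of constant $t$ and $r$, or of constant $v$ and $r$. If $\rho$ is the distance to the horizon along $\Sigma$, then $N=\kappa\rho+O(\rho^3)$.

The \emph{Euclidean section} $\cE=\cE_0\times\R^p$ carries the metric $g_\cE=N^2d\tau^2+g_\Sigma$, where $\tau$ has period $2\pi/\kappa$. The factor $\cE_0\cong\R^2\times\bS^n$ is smooth, complete, Ricci flat and of bounded geometry. The set $\{\rho=0\}$, called the \emph{bolt}, has codimension two.

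\subsection{First statement of the main theorem}
\begin{theorem}\label{thm:0}
There is $k_*=k_*(n)>0$ with the following property. Modulo gauge, the black brane has exactly one exponentially growing mode for each wave vector $k\in\R^p$ with $0<|k|<k_*$, and none for $|k|\geq k_*$. The growing mode is spherically symmetric and its growth rate is real.
\end{theorem}

The precise version is Theorem~\ref{thm:main}. We note three points.
\begin{itemize}
\item[\bf 1.] If $\R^p$ is replaced by a torus $\R^p/\Gamma$, then $k$ ranges over $2\pi\Gamma^*$. So growing modes with $k\neq0$ exist exactly when this lattice has a nonzero vector shorter than $k_*$. For a string of length $L$ the condition is $L>2\pi/k_*$. The case $k=0$ is the classical one recalled above, and we do not revisit it.
\item[\bf 2.] We have $\frac{n-1}{2}\leq k_*^2\leq\frac{(n-1)(n+2)}{2}$; see Remark~\ref{rem:bounds}.
\item[\bf 3.] The theorem concerns growing modes. We do not prove boundedness or decay of general solutions.
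\end{itemize}

\subsection{Overall scheme and main difficulties}
\subsubsection{Overall scheme} The proof has three steps.
\begin{enumerate}
\item \emph{Static positivity.} The Lichnerowicz operator of $\cE$ is nonnegative on static tensors with zero spherical average.
\item \emph{Energy identity.} A mode growing like $e^{\Omega t}$ satisfies $\cS+\Omega^2\cT=0$, where $\cS$ and $\cT$ are its potential and kinetic energies. We show that $\cT>0$ unless the mode is pure gauge. For nonspherical modes, step (1) yields $\cS\geq0$, which is incompatible with growth.
\item \emph{The spherical sector.} Here we count the growing modes by Sturm theory.
\end{enumerate}

\subsubsection{Main difficulties} In step (1) the scalar-type perturbations form a system of up to four equations with an indefinite potential. In the first harmonic there is no room to spare, because translating the black hole gives a zero mode.

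In step (2), $\cS$ is the second variation of the Euclidean action, which is negative in conformal directions. These can be removed by adjusting the lapse, but the adjustment displaces the bolt. We compute the effect of the displacement, and it has a favorable sign (Lemma~\ref{lem:pot}).

In step (3) the Schr\"odinger potential is not monotone in $k$, so it is not evident that the unstable wave numbers form an interval.

\subsection{The Darboux transforms}
In \cite{OS} the translation mode has a positive radial profile $\nu_0$, and the operator in the first harmonic is factorized through $\nu_0\partial_\rho\nu_0^{-1}$. On $\cE_0$, the Hessian of any harmonic function $u(r)Y_\ell$ is a pure gauge zero mode of the Lichnerowicz operator. For $\ell=1$ it is the translation mode. We find a basis in which all components $U_i^0$ of this Hessian are positive and all couplings are nonpositive. The quadratic form is then a sum of squares, whose first order terms are the Darboux transforms $U^0_i\partial_\rho((U_i^0)^{-1}U_i)$.

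In the spherical sector, a first order transform carries zero energy solutions of the Schr\"odinger equation to solutions of $\cK\Phi=-k^2\Phi$, with $\cK$ independent of $k$. It preserves the number of zeros. The operator $\cK$ has an explicit zero mode, coming from scaling, with exactly one zero.

\subsection{Second statement of the main theorem}
\begin{definition}\label{def:mode}
Let $\operatorname{Re}\Omega>0$ and $k\in\R^p\setminus\{0\}$. A \emph{mode} with parameters $(\Omega,k)$ is a complex symmetric 2-tensor $h$ solving $\delta\!\Ric(h)=0$ such that:
\begin{enumerate}
\item $\cL_{\partial_t}h=\Omega h$, and $\cL_eh=i(k\cdot e)h$ for every constant vector $e\in\R^p$;
\item $h$ is smooth on $\{r\geq1\}$ in the ingoing coordinates $(v,r)$;
\item $h$ and all its derivatives are square integrable on $\Sigma\cap\{r>2\}$, per unit volume of $\R^p$.
\end{enumerate}
It is \emph{pure gauge} if $h=\cL_\xi g$ for a vector field $\xi$ satisfying (1) and (2).
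\end{definition}

Let $P=n-\frac{n+1}{2}s$, so that $P\geq\kappa$. Let $\cK$ be the Friedrichs realization in $L^2((1,\infty),r^nP^{-2}dr)$ of
\begin{equation}\label{eq:K}
\cK=-\frac{P^2}{r^n}\partial_r\Big(\frac{r^nf}{P^2}\partial_r\Big)-\frac{(n-1)^2(n+1)}{2r^{2n}P}.
\end{equation}

\begin{theorem}\label{thm:main}
The operator $\cK$ has exactly one negative eigenvalue $-k_*^2$. There is a function $\Omega_*:(0,k_*)\to(0,\kappa)$ such that the following holds for all $\operatorname{Re}\Omega>0$ and $k\neq0$. If $|k|<k_*$ and $\Omega=\Omega_*(|k|)$, then the space of modes modulo pure gauge modes is one-dimensional, and it is spanned by an $SO(n+1)$-invariant mode. In all other cases every mode is pure gauge.
\end{theorem}

\begin{remark}
Let $p=1$, with flat coordinate $z$. The modes with $h(\partial_z,\cdot)=0$ are $e^{ikz}$ times the transverse traceless mode solutions of $\Box h+2\mathring Rh=k^2h$ on Schwarzschild, where $\mathring R$ is the action of the curvature on symmetric tensors. By Lemma~\ref{lem:axial}, Theorem~\ref{thm:main} therefore also classifies the growing modes of a Fierz--Pauli field of mass $|k|>0$.
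\end{remark}

\subsection{Further discussions}
Several ingredients have antecedents. The negative mode of Euclidean Schwarzschild was found by Gross, Perry and Yaffe \cite{GPY}, who analyzed the static spectrum in four dimensions. Its relation to the Gregory--Laflamme threshold was explained by Reall \cite{Rea}. The operator $\cK$ is conjugate to the one Kol \cite{Kol} derived for this mode, and \eqref{eq:master} is a form of the known spherical master equation \cite{HM,Col,BCP}.

The splitting of the energy and the positivity of its kinetic part follow \cite{HW,PW}. The horizon identity in Lemma~\ref{lem:horizon} is familiar from \cite{BDGL}. Positive zero modes of cooperative systems were used for vortices in \cite{Mir,GS}, and the scalar analogue for black holes is the $S$-deformation of \cite{IK}. For recent progress on a coupled mode stability problem in four dimensions, see \cite{Hin}.

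The new contributions are the factorization of the coupled system in all dimensions, the deduction of mode stability from it, and the exact count of spherical modes.

\subsection{Outline of the paper}
Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:proof} states three propositions and derives Theorem~\ref{thm:main} from them. They are proved in Sections~\ref{sec:darboux}, \ref{sec:energy} and~\ref{sec:sym}. Appendix~\ref{app} contains the curvature computations.

\section{Preliminaries}\label{sec:prelim}
\subsection{Notation and conventions}
\subsubsection{Derivatives} A prime denotes $\partial_r$ at fixed $t$, and $\partial_\rho=N\partial_r$. We put $a=\partial_\rho N/N$ and $b=N/r$. The connection of $\sigma$ is $\sn$. The linearized Ricci tensor, scalar curvature and Einstein tensor are $\delta\!\Ric$, $\delta R$ and $\delta G$.

\subsubsection{The flat directions} We rotate $\R^p$ so that the wave vector points along the first coordinate $z$, and write $k>0$ for its length. All perturbations depend on the flat coordinates only through $e^{ikz}$. Inner products are Hermitian. Integrals omit the flat directions and $\tau$, so that $\int_\cE F=\int_\Sigma NF$ for static $F$.

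\subsubsection{Symmetry types} The compact group $\mathsf G=SO(n+1)\times O(p-1)$ acts by isometries fixing $z$. A tensor is \emph{symmetric} if it is $\mathsf G$-invariant. It is of \emph{nonsymmetric type} if it lies in a single nontrivial isotypic component, in which case its angular dependence ranges over a finite-dimensional space. All our constructions are linear and commute with $\mathsf G$, so they preserve the type.

A tensor on $\cE$ or $\cE_0$ is \emph{static} if it is invariant under $\tau\mapsto\tau+c$ and $\tau\mapsto-\tau$.

\subsubsection{Behavior at the ends} We write $O(\rho^\gamma)$ for a tensor whose components in a static orthonormal frame are bounded by $C\rho^\gamma$ near $\rho=0$, and remain so under $\rho\partial_\rho$ and derivatives along $\cX$. All perturbations in Section~\ref{sec:energy} satisfy condition (3) of Definition~\ref{def:mode}, so no boundary terms arise at infinity.

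\subsection{Quadratic forms on the Euclidean section}
For symmetric 2-tensors $h\in H^1(\cE)$ let
\begin{align}
\cQ(h)&=\int_\cE|\nabla h|^2-2\langle\mathring Rh,h\rangle,\notag\\
\cS(h)&=\cQ(h)-2\big\|\dv h-\tfrac12d\tr h\big\|_{L^2}^2-\tfrac12\|d\tr h\|_{L^2}^2.\label{eq:S}
\end{align}
Thus $\cQ$ is the form of the Lichnerowicz operator $\Delta_L=\nabla^*\nabla-2\mathring R$. The Hermitian form associated with $\cS$ satisfies
\begin{equation}\label{eq:SG}
\cS(h,\tilde h)=2\int_\cE\langle\delta G(h),\tilde h\rangle
\end{equation}
for test tensors. By density,\[
\cS(h+\cL_\zeta g_\cE)=\cS(h)\qquad\text{for }\zeta\in H^2.
\]

The bolt has zero capacity, so smooth compactly supported tensors vanishing near it are dense in $H^1$. Static tensors of size $O(\rho^\epsilon)$ with $\epsilon>0$ belong to $H^1$ near the bolt. Formula \eqref{eq:SG} holds for them, since the boundary term is $O(\rho^{2\epsilon})$.

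\subsection{The axial gauge}
\begin{lemma}\label{lem:axial}
Every mode $h$ differs by a pure gauge mode from a unique mode $h^{\rm ax}$ with $h^{\rm ax}(\partial_z,\cdot)=0$. The map $h\mapsto h^{\rm ax}$ commutes with $\mathsf G$. If $h=\cL_\xi g$ on $\{r>1\}$, with $\xi$ smooth there and satisfying (1), then $h^{\rm ax}=0$.
\end{lemma}
\begin{proof}
We have $(\cL_\xi g)(\partial_z,\cdot)=ik\xi^\flat+d\xi_z$, and the $z$-component of this form is $2ik\xi_z$. So the equation $(h+\cL_\xi g)(\partial_z,\cdot)=0$ determines $\xi$ uniquely, as a first order differential expression in $h$ with parallel coefficients. All the claims follow, the last one by continuity up to $r=1$.
\end{proof}

\subsection{Sturm theory}\label{sec:sturm}
We use the following form of the oscillation theorem \cite[Chapter~14]{Wei}. Let $c_1,c_0$ be smooth on $[1,\infty)$, where $c_1$ is positive for $r>1$ and has a simple zero at $r=1$. Consider the form $\int c_1|u'|^2+c_0|u|^2$ on $C_c^\infty(1,\infty)$. Its Morse index equals the number of zeros in $(1,\infty)$ of the nonzero solution of $(c_1u')'=c_0u$ that is smooth at $r=1$.

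\section{The main propositions and the proof of the main theorem}\label{sec:proof}
\begin{proposition}\label{prop:Q}
If $h\in H^1(\cE)$ is static and of nonsymmetric type, then $\cQ(h)\geq0$.
\end{proposition}

\begin{proposition}\label{prop:nonsym}
Every mode of nonsymmetric type is pure gauge.
\end{proposition}

\begin{proposition}\label{prop:sym}
Theorem~\ref{thm:main} holds within the class of symmetric modes.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $h$ be a mode. The isotypic projections of $h^{\rm ax}$ are modes in axial gauge. The nontrivial ones vanish by Proposition~\ref{prop:nonsym} and Lemma~\ref{lem:axial}. Hence $h^{\rm ax}$ is symmetric, and Proposition~\ref{prop:sym} applies.
\end{proof}

\section{Darboux factorization of the Lichnerowicz operator}\label{sec:darboux}
In this section we prove Proposition~\ref{prop:Q}.

\subsection{Reductions}
The connection preserves the blocks of $h$ with respect to $\cE=\cE_0\times\R^p$, and $\mathring R$ acts only on the $\cE_0$ block. This block has zero $SO(n+1)$-average, because $O(p-1)$ acts trivially on it. Its trace decouples and contributes a nonnegative term. It therefore suffices to treat a real, static, trace-free tensor $h$ on $\cE_0$ with zero spherical average. By density we may take it smooth and compactly supported in $\{0<\rho<\infty\}$.

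In an orthonormal frame write
\[
h_{\tau\tau}=A,\qquad h_{\rho\rho}=B,\qquad h_{\rho j}=w_j,\qquad h_{ij}=C\delta_{ij}+\chi_{ij},
\]
with $\chi$ trace-free. We regard $w$ and $\chi$ as $\rho$-dependent tensors on the unit sphere. Since $A+B+nC=0$, the diagonal part is determined by $A$ and
\[
X=B-C.
\]
Put $e(\cdot)=|\partial_\rho\cdot|^2+r^{-2}|\sn\cdot|^2$. By Appendix~\ref{app:Q}, $\cQ(h)$ is the integral against $Nr^n\,d\rho\,d\sigma$ of
\begin{equation}\label{eq:Q}
\begin{split}
&\tfrac{n+2}{n+1}e(A)+\tfrac n{n+1}e(X)+2e(w)+e(\chi)+2a^2\Big(\frac{(n+2)A-nX}{n+1}\Big)^2\\
&\quad-\frac{2n(n-1)s}{(n+1)r^2}X\big((n+2)A+X\big)+\frac{2nf}{r^2}X^2+\frac2{r^2}|\chi|^2\\
&\quad+\Big(2a^2+\frac{(2n+6)f-2(n-1)s}{r^2}\Big)|w|^2-\frac{8N}{r^2}\big(\langle\sn X,w\rangle+\langle\sn w,\chi\rangle\big).
\end{split}
\end{equation}

Split $w$ into a gradient and a divergence-free part. Split $\chi$ into a trace-free Hessian and a part orthogonal to all trace-free Hessians. The form decouples accordingly, since $\sn^*\sn$ preserves these splittings and the divergence of a trace-free Hessian is a gradient.

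\subsection{The vector and tensor parts}
Here $A=X=0$ and $\dv w=0$, so
\[
\int_{\bS^n}|\sn w|^2=\int_{\bS^n}2|\Sym\sn w|^2+(n-1)|w|^2.
\]
The eigenvalues of $\sn^*\sn$ on trace-free symmetric tensors are among $L-2n$, $L-n-2$ and $L-2$, where $L=\ell(\ell+n-1)$ and $\ell\geq2$ \cite{RO}. All of these are at least $2$. Since $s,N\leq1$, the spherical integral of \eqref{eq:Q} is at least
\[
\frac1{r^2}\int_{\bS^n}4|\Sym\sn w|^2+4|\chi|^2-8|\Sym\sn w||\chi|\geq0.
\]

\subsection{The scalar part}
The remaining form is a sum over real spherical harmonics $Y$ of degree $\ell\geq1$, with eigenvalue $L=\ell(\ell+n-1)\geq n$. For one harmonic, write
\[
A=U_1Y,\qquad X=U_2Y,\qquad w=U_3\sn Y,\qquad\chi=U_4(\sn^2Y)^\circ,
\]
where $\circ$ denotes the trace-free part and $U_4$ is omitted if $\ell=1$. Then \eqref{eq:Q} gives
\begin{equation}\label{eq:sector}
\cQ(h)=\int_0^\infty\Big(\sum_im_i(\partial_\rho U_i)^2+\sum_{i,j}V_{ij}U_iU_j\Big)Nr^n\,d\rho,
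\end{equation}
with constants $m_i>0$ and a symmetric matrix $V(\rho)$. The only couplings in \eqref{eq:Q} are those of $A$ with $X$, of $X$ with $w$, and of $w$ with $\chi$. Each has a negative sign. Thus
\begin{equation}\label{eq:coop}
V_{ij}\leq0\qquad(i\neq j).
\end{equation}

\begin{lemma}\label{lem:zero}
The Euler--Lagrange system of \eqref{eq:sector} has a solution $U^0$ all of whose components are positive on $(0,\infty)$.
\end{lemma}
\begin{proof}
Let $u$ be the solution of $(r^nfu')'=Lr^{n-2}u$ that is smooth at $r=1$ with $u(1)=1$. Then $u>0$ and $u'>0$, and $uY$ is harmonic on $\cE_0$. On a Ricci flat manifold $\Delta_L\nabla^2=-\nabla^2\Delta$. Hence $\nabla^2(uY)$ is trace-free and is annihilated by $\Delta_L$.

For this Hessian $A=\frac12f'u'Y$ and $C=\big(\frac{fu'}r-\frac{Lu}{nr^2}\big)Y$, while $X=-A-(n+1)C$. With $\lambda=ru'/u$ and $\Pi=n+1-\frac{n+3}2s>0$, its components are
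\[
U_1^0=\frac{f'u'}2,\qquad U_2^0=\frac u{r^2}\Big(\frac{(n+1)L}n-\Pi\lambda\Big),\qquad U_3^0=\frac{Nu}{r^2}(\lambda-1),\qquad U_4^0=\frac u{r^2}.
\]
We must show that $1<\lambda<\bar\lambda$, where $\bar\lambda=\frac{(n+1)L}{n\Pi}$. We have
\[
\mathcal F(\lambda):=rf\lambda'+f\lambda^2+(n-1)\lambda-L=0,\qquad\lambda(1)=\frac L{n-1}\in\big(1,\bar\lambda(1)\big).
\]
Now $\mathcal F(1)=f+n-1-L<0$. Using $L\geq n$, we also find
\begin{align*}
\frac{\Pi}{\bar\lambda}\mathcal F(\bar\lambda)&=-\frac{(n-1)(n+3)}2sf+\frac{(n+1)L}nf+(n-1)\Pi-\frac{n\Pi^2}{n+1}\\
&\geq2s+\frac{(n+3)(n^2-3n-2)}{4(n+1)}s^2.
\end{align*}
The coefficient of $s^2$ is $-\frac53$ for $n=2$, is $-\frac34$ for $n=3$, and is positive for $n\geq4$. So $\mathcal F(\bar\lambda)>0$. At a first contact of $\lambda$ with either barrier, these strict inequalities would give $\lambda'$ the wrong sign relative to that barrier.
\end{proof}

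\begin{proof}[Proof of Proposition~\ref{prop:Q}]
Multiply the $i$-th equation for $U^0$ by $U_i^2/U_i^0$, integrate by parts, sum over $i$, and subtract the result from \eqref{eq:sector}. This gives the factorization
\[
\cQ(h)=\int_0^\infty\Big[\sum_im_i\Big(U_i^0\partial_\rho\frac{U_i}{U_i^0}\Big)^2-\sum_{i<j}V_{ij}U_i^0U_j^0\Big(\frac{U_i}{U_i^0}-\frac{U_j}{U_j^0}\Big)^2\Big]Nr^n\,d\rho.
\]
The right-hand side is nonnegative by \eqref{eq:coop} and Lemma~\ref{lem:zero}.
\end{proof}

\section{The energy identity and the nonsymmetric modes}\label{sec:energy}
Throughout this section $h$ is a mode of nonsymmetric type, and $0<\epsilon<\min(1,\operatorname{Re}\Omega/\kappa)$.

\subsection{A gauge adapted to the horizon}
\begin{lemma}\label{lem:horizon}
After adding $\cL_\xi g$, with $\xi$ smooth on $\{r>1\}$ and satisfying (1) and (3) of Definition~\ref{def:mode}, we have $h=-2N\nu\,dt^2+\gamma$. Here $\gamma$ is tangent to the slices of constant $t$, and on $\Sigma$
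\begin{equation}\label{eq:hor}
\nu/N=O(\rho^\epsilon),\qquad\gamma=O(\rho^\epsilon),\qquad\tr_\cX\gamma=O(\rho^{2+\epsilon}).
\end{equation}
\end{lemma}
\begin{proof}
We first work in ingoing coordinates. Let $\xi=\xi^r\partial_r+\xi_\cX$, with $\xi_\cX$ tangent to $\cX$, be supported near $r=1$. On the horizon,
\[
(\cL_\xi g)(\partial_v,\cdot)|_\cX=d_\cX\xi^r+\Omega\xi_\cX^\flat,\qquad\tr_\cX\cL_\xi g=2\dv_\cX\xi_\cX+2n\xi^r.
\]
Eliminating $\xi_\cX$ leaves the operator $-\Delta_\cX+n\Omega$ acting on $\xi^r$. It is invertible because $\operatorname{Re}\Omega>0$. So we can arrange that $h(\partial_v,\cdot)|_\cX=0$ and $\tr_\cX h=0$ on the horizon.

We claim that then $h_{vv}=0$ on the horizon as well. Write $h=h_{vv}dv^2+\hat h$. Under a small perturbation by the real or imaginary part of $\hat h$, the hypersurface $\{r=1\}$ remains null with generator $\partial_v$. Its expansion is of second order and its shear is of first order in the perturbation. Raychaudhuri's equation gives $\delta\!\Ric(\hat h)_{vv}=0$ there.

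On the other hand, replacing $f$ in the ingoing form of $g$ by an arbitrary function $F$ gives a Kerr--Schild metric with
\[
\Ric_{vv}=\tfrac12\Delta_\cX F-\tfrac n{2r}\partial_vF+\tfrac12F\big(\partial_r^2F+\tfrac nr\partial_rF\big).
\]
Linearize at $F=f$ and use $f''+nf'/r=0$. We obtain $(-\Delta_\cX+n\Omega)h_{vv}=0$ on the horizon, which proves the claim.

In ingoing coordinates, $\partial_t=\partial_v$ and $\partial_\rho=N\partial_r+N^{-1}\partial_v$. Moreover $r-1=O(\rho^2)$ and $e^{\Omega r_*}=O(\rho^\epsilon)$. Hence on $\Sigma$ we have $h=O(\rho^\epsilon)$ and $\tr_\cX h=O(\rho^{2+\epsilon})$. The shift $\beta=h(\partial_t,\cdot)|_\Sigma$ has $\beta_\rho=O(\rho^{1+\epsilon})$ and $\beta|_\cX=O(\rho^{2+\epsilon})$. The spatial vector field $-\beta^\sharp/\Omega$ removes the shift. Since $a=O(\rho^{-1})$ and $b=O(\rho)$, it preserves the bounds on $h$ and $\tr_\cX h$.
\end{proof}

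\subsection{The equations on the Euclidean section}
Unless marked otherwise, operators in the rest of this section refer to $g_\Sigma$. This metric is scalar flat and satisfies $\nabla^2N=N\Ric$. For a function $\phi$ on $\Sigma$ put
\[
\Lambda\phi=2N\phi\,d\tau^2,\qquad\cM\phi=\nabla^2\phi-(\Delta\phi)g_\Sigma-\phi\Ric.
\]
Then $\dv\cM\phi=0$. Varying the lapse in the curvature of $N^2d\tau^2+g_\Sigma$ gives, for $\rho>0$,
\begin{equation}\label{eq:lapse}
\delta G_\cE(\Lambda\phi)=-N^{-1}\cM\phi,\qquad\delta R_\cE(\Lambda\phi)=-2N^{-1}\Delta\phi.
\end{equation}

Associate with the mode the static tensor $h_\cE=\Lambda\nu+\gamma$, and let $\pi=\gamma-(\tr\gamma)g_\Sigma$. The perturbed time slices have second fundamental form $\Omega\gamma/2N$. Thus the Lorentzian $\delta\!\Ric(h)$ exceeds its static counterpart by $\Omega^2\gamma/2N^2$ in the spatial components, and by $\Omega^2\tr\gamma/2N^2$ in the component $\delta\!\Ric^t{}_t$. Together with the momentum constraint, this gives
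\begin{equation}\label{eq:eucl}
2\,\delta G_\cE(h_\cE)=-\frac{\Omega^2}{N^2}\pi,\qquad\delta R_\cE(h_\cE)=-\frac{\Omega^2}{N^2}\tr\gamma,\qquad\dv\frac\pi N=0.
\end{equation}
By \eqref{eq:SG} and \eqref{eq:hor}, we arrive at the energy identity
\begin{equation}\label{eq:energy}
\cS(h_\cE)+\Omega^2\cT(\gamma)=0,\qquad\cT(\gamma)=\int_\Sigma\frac{|\gamma|^2-|\tr\gamma|^2}N.
\end{equation}

We will twice solve $\Delta u=F$ with $F=O(\rho^{\epsilon-1})$. In each spherical harmonic this is the equation
\[
r^{-n}\partial_\rho(r^n\partial_\rho u)-(Lr^{-2}+k^2)u=F.
\]
The operator is coercive because $k>0$, and $F$ is integrable near $\rho=0$. So there is a solution satisfying condition (3) with either a Dirichlet or a Neumann condition at $\rho=0$. Integrating twice yields
\begin{equation}\label{eq:exp}
u=u_0+\rho u_1+O(\rho^{1+\epsilon}),
\end{equation}
where $u_0$ and $u_1$ are functions on $\cX$.

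\subsection{The kinetic energy}
\begin{lemma}\label{lem:kin}
We have $\cT(\gamma)\geq0$. If equality holds, the mode is pure gauge.
\end{lemma}
\begin{proof}
Solve $\Delta u=\tr\gamma/N$ with $u_0=0$, and set
\[
\eta=N\nabla u-u\nabla N=O(\rho^{1+\epsilon}),\qquad\gamma_u=\tfrac12\cL_\eta g_\Sigma=N(\nabla^2u-u\Ric).
\]
Then $\gamma-\gamma_u$ is trace-free, and $\gamma_u-(\tr\gamma_u)g_\Sigma=N\cM u$. Both $\pi/N$ and $\cM u$ are divergence-free and $O(\rho^{\epsilon-1})$. Their pairings with $\nabla\eta$ therefore integrate to zero, which means that $\cT(\gamma,\gamma_u)=\cT(\gamma_u)=0$. Hence
\[
\cT(\gamma)=\cT(\gamma-\gamma_u)=\int_\Sigma N^{-1}|\gamma-\gamma_u|^2.
\]

Suppose that $\gamma=\gamma_u$, and let $\xi=\frac12e^{\Omega t}(\Omega N^{-1}u\,\partial_t+\eta)$. Then $\cL_\xi g$ has zero shift and spatial part $\gamma$. So $h-\cL_\xi g$ is a solution that perturbs only the lapse, say by $\phi$. Equations \eqref{eq:lapse} and \eqref{eq:eucl} give $\cM\phi=0$. Taking the trace gives $\Delta\phi=0$, and then the $zz$-component reads $k^2\phi=0$. Thus $h=\cL_\xi g$ on $\{r>1\}$, and Lemma~\ref{lem:axial} applies.
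\end{proof}

\subsection{The potential energy}
\begin{lemma}\label{lem:scalarflat}
Let $\tilde h\in H^1(\cE)$ be static and of nonsymmetric type, with $\delta R_\cE(\tilde h)=0$ for $\rho>0$. Then $\cS(\tilde h)\geq0$.
\end{lemma}
\begin{proof}
In this proof all operators refer to $\cE$. The distribution $\delta R(\tilde h)=\dv\dv\tilde h-\Delta\tr\tilde h$ lies in $H^{-1}$ and is supported on the bolt, so it vanishes. Since $\nabla^*\nabla\geq k^2$, there is a unique $\zeta\in H^2$ with
\[
\nabla^*\nabla\zeta=\dv\tilde h-\tfrac12d\tr\tilde h.
\]
The tensor $h'=\tilde h+\cL_\zeta g_\cE$ is static, is of the same type, and satisfies $\dv h'=\frac12d\tr h'$. Then $0=\delta R(h')=-\frac12\Delta\tr h'$, so $\tr h'=0$. By \eqref{eq:S} and Proposition~\ref{prop:Q},
\[
\cS(\tilde h)=\cS(h')=\cQ(h')\geq0.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:pot}
We have $\cS(h_\cE)\geq0$.
\end{lemma}
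\begin{proof}
Solve $\Delta\phi=-\Omega^2\tr\gamma/2N$ with the Neumann condition. By \eqref{eq:exp}, $\phi=\phi_0+O(\rho^{1+\epsilon})$. By \eqref{eq:lapse} and \eqref{eq:eucl}, $\delta R_\cE(h_\cE+\Lambda\phi)=0$ for $\rho>0$.

The tensor $\Lambda\phi$ is singular at the bolt unless $\phi_0=0$, and we correct this by moving the bolt. Let $\xi$ be a vector field on $\Sigma$ that vanishes for large $\rho$ and equals
\[
\kappa^{-1}\big(\phi_0\partial_\rho-\rho\operatorname{grad}_\cX\phi_0\big)
\]
near $\rho=0$, with the gradient taken in the horizon metric. Then $\xi N=\phi_0+O(\rho^2)$ and $\cL_\xi g_\Sigma=O(\rho)$. Hence
\[
j:=\Lambda\phi-\cL_\xi g_\cE=\Lambda(\phi-\xi N)-\cL_\xi g_\Sigma=O(\rho^\epsilon).
\]
Lemma~\ref{lem:scalarflat} gives $\cS(h_\cE+j)\geq0$.

We now evaluate the terms involving $j$ by means of \eqref{eq:SG}. First, by \eqref{eq:eucl},
\[
\cS(h_\cE,j)=2\Omega^2\int_\Sigma\langle\pi/N,\nabla\xi\rangle=-2\Omega^2\lim_{\rho\to0}\int_\cX N^{-1}\pi(\partial_\rho,\bar\xi)=0.
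\]
Indeed, $\pi(\partial_\rho,\partial_\rho)=-\tr_\cX\gamma=O(\rho^{2+\epsilon})$, and the tangential part of $\xi$ is $O(\rho)$.

Second, $\delta G_\cE(j)=-\cM\phi/N$ for $\rho>0$, so
\[
\cS(j)=4\int_\Sigma\langle\cM\phi,\nabla\xi\rangle=-4\lim_{\rho\to0}\int_\cX\cM\phi(\partial_\rho,\bar\xi).
\]
The mixed components of $\cM\phi$ are bounded, and
\[
\cM\phi(\partial_\rho,\partial_\rho)=-\Delta_\cX\phi-nb\,\partial_\rho\phi-\tfrac12f''\phi\longrightarrow(-\Delta_\cX+n\kappa)\phi_0.
\]
Therefore
\[
\cS(j)=-\frac4\kappa\int_\cX|d_\cX\phi_0|^2+n\kappa|\phi_0|^2\leq0.
\]
We conclude that $\cS(h_\cE)=\cS(h_\cE+j)-\cS(j)\geq0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:nonsym}]
If the mode is not pure gauge, then $\cT(\gamma)>0$ by Lemma~\ref{lem:kin}. Lemma~\ref{lem:pot} and \eqref{eq:energy} then give $\Omega^2\in(-\infty,0]$. This contradicts $\operatorname{Re}\Omega>0$.
\end{proof}

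\section{The symmetric modes}\label{sec:sym}
In this section we prove Proposition~\ref{prop:sym}. We suppress the factor $e^{\Omega t+ikz}$. The radial functions that are regular on the future horizon then form the space
\[
\cR=e^{\Omega r_*}C^\infty([1,\infty)).
\]
Because $\operatorname{Re}\Omega>0$, the operator $f\partial_r$ is a bijection of $\cR$. On the leading coefficient at $r=1$ it acts as multiplication by $\Omega$.

\subsection{Reduction to a first order system}
For a symmetric mode, the only possible component involving the flat directions orthogonal to $z$ is a multiple $\varpi$ of their metric. It solves $\Box_g\varpi=0$, so
\[
\int_1^\infty\big(\Omega^2f^{-1}|\varpi|^2+f|\varpi'|^2+k^2|\varpi|^2\big)r^n\,dr=0.
\]
Hence $\varpi=0$, and we may assume that $p=1$.

For a scalar $\theta$, consider the vector field $ik\theta\,\partial_z-\nabla\theta$, with the gradient taken along the Schwarzschild factor. It changes $h$ by
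\begin{equation}\label{eq:theta}
-2\nabla^2\theta-2k^2\theta\,dz^2.
\end{equation}
The spherical part of this tensor is $-2rf\theta'\sigma$. Starting from $h^{\rm ax}$, there is thus a unique $\theta\in\cR$ that removes the spherical part. The result is regular on the horizon, grows at most polynomially in $r$, and has the form
\begin{equation}\label{eq:ansatz}
h_{tt}=-2\alpha,\qquad h_{tr}=\Omega J/f,\qquad h_{rr}=2\beta/f^2,\qquad h_{zz}=2Z,
\end{equation}
with all other components zero.

Let $\fd=f\partial_r-\frac12f'$. By Appendix~\ref{app:sym}, the linearized Einstein equations for \eqref{eq:ansatz} are equivalent to
\begin{align}
&fr^{-n}(r^nJ)'=2\beta,\label{eq:E1}\\
&\fd\alpha+\tfrac12\Omega^2J=P\beta/r,\label{eq:E2}\\
&\fd Z=\tfrac12k^2J+n\beta/r,\label{eq:E3}\\
&\tfrac nr(f\alpha'-f'\alpha+\Omega^2J)+\tfrac PrfZ'-\tfrac{n(n-1)}{r^2}\beta=k^2\alpha+\Omega^2Z.\label{eq:E4}
\end{align}
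Define
\[
\Psi=r^n\Big(fZ'-\frac nr\beta\Big),\qquad\Phi=\alpha+\frac{\Omega^2}{k^2}Z,\qquad D=k^2r^{n+1}+n\kappa,\qquad P_\Omega=P+\frac{n\Omega^2}{k^2}.
\]
Equation \eqref{eq:E3} says that $\frac12k^2J=r^{-n}\Psi-\frac12f'Z$. We use it to eliminate $J$, and we use \eqref{eq:E2} to eliminate $\alpha'$ from \eqref{eq:E4}. Since $r^nf'=2\kappa$ and $2P-(n-1)=(n+1)f$, equations \eqref{eq:E1}, \eqref{eq:E2} and \eqref{eq:E4} become
\begin{equation}\label{eq:three}
r\fd\Psi=D\beta,\qquad r\fd\Phi=P_\Omega\beta,\qquad n(n+1)r^{n-1}f\beta=D\Phi-P_\Omega\Psi.
\end{equation}

In terms of $y=\Psi/N$, $x=\Phi/N$ and $W=n(n+1)r^nf^2$, this is the system
\begin{equation}\label{eq:system}
y'=\frac DW(Dx-P_\Omega y),\qquad x'=\frac{P_\Omega}W(Dx-P_\Omega y).
\end{equation}
A direct computation gives
\[
P_\Omega D'-P'D=n(n+1)r^n\big(\Omega^2+k^2f-\tfrac14f'^2\big).
\]
Eliminating $x$ from \eqref{eq:system} therefore yields
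\begin{equation}\label{eq:y}
(qf^2y')'=q\big(\Omega^2+k^2f-\tfrac14f'^2\big)y,\qquad q=r^n/D^2.
\end{equation}
For any weight $q$ we have the identity
\begin{equation}\label{eq:conj}
(qf^2y')'+\tfrac14qf'^2y=N\big[(qf\Psi')'-\tfrac12(qf')'\Psi\big].
\end{equation}
So \eqref{eq:y} is equivalent to the master equation
\begin{equation}\label{eq:master}
-\frac fq(qf\Psi')'+k^2f\Big(1-\frac{n^2-1}D\Big)\Psi=-\Omega^2\Psi.
\end{equation}
Let $\mathcal A_k$ be the operator on the left, acting in $L^2(qf^{-1}dr)$. Conjugation by $\sqrt q$ turns it into $-\partial_{r_*}^2+V$, where $V\to0$ as $r_*\to-\infty$ and $V\to k^2$ as $r_*\to\infty$. It is self-adjoint, with essential spectrum $[0,\infty)$.

\subsection{Modes and eigenfunctions}
\begin{lemma}\label{lem:bij}
The map $h\mapsto\Psi$ identifies symmetric modes modulo pure gauge with $\ker(\mathcal A_k+\Omega^2)$. If this kernel is nontrivial, then $0<\Omega<\kappa$.
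\end{lemma}
\begin{proof}
For a mode, $Z$ and $\beta=\frac12h(\nabla r,\nabla r)$ lie in $\cR$, and hence so does $\Psi$. At infinity, solutions of \eqref{eq:master} behave like $\exp(\pm r\sqrt{\Omega^2+k^2})$ up to powers of $r$. Since $\Psi$ is polynomially bounded, it decays exponentially. So $\Psi\in\ker(\mathcal A_k+\Omega^2)$. If $\Psi=0$, then $\beta=\Phi=0$ by \eqref{eq:three}, and $Z$ is a constant in $\cR$. It follows that $Z=J=\alpha=0$. The map is thus injective.

Conversely, let $\Psi$ be an eigenfunction. Then $\Omega$ is real and positive, $\Psi$ decays exponentially, and $\Psi\in\cR$ by Frobenius theory. Multiplying \eqref{eq:y} by $\bar y$ and integrating gives
\[
\int_1^\infty q\Big(f^2|y'|^2+\big(\Omega^2+k^2f-\tfrac14f'^2\big)|y|^2\Big)dr=0.
\]
As $0<f'\leq2\kappa$, we obtain $\Omega<\kappa$.

Define $\beta$ and $\Phi$ by the first and third equations of \eqref{eq:three}. The second then follows from \eqref{eq:y}. Define $Z\in\cR$ by $fZ'=r^{-n}\Psi+n\beta/r$, then $J$ by \eqref{eq:E3}, and $\alpha=\Phi-\Omega^2Z/k^2$. All these functions lie in $\cR$ and solve \eqref{eq:E1}--\eqref{eq:E4}.

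We check regularity on the horizon. For the leading coefficients at $r=1$, equation \eqref{eq:E1} gives $\Omega J=2\beta$, and \eqref{eq:E2} gives $(\Omega-\kappa)(\alpha+\beta)=0$. Hence the ingoing components $h_{vv}=-2\alpha$ and $h_{vr}=(\Omega J+2\alpha)/f$ are regular. The remaining ingoing component is regular by \eqref{eq:ingoing}.

Finally, apply \eqref{eq:theta} with $\theta=Z/k^2$ to pass to the axial gauge. The result is regular on the horizon. It is unchanged if a constant is added to $Z$, because this changes $(\alpha,J,Z)$ by a tensor of the form \eqref{eq:theta} with $\theta$ constant. Choosing the constant so that $Z$ decays at infinity shows that the result decays exponentially. It is therefore a mode, and its image is $\Psi$.
\end{proof}

\subsection{Counting the eigenvalues}
\begin{proof}[Proof of Proposition~\ref{prop:sym}]
The function $\Phi_0=(n+1)s-2$, which is the variation of $f$ under a change of mass combined with a rescaling of time, solves $\cK\Phi_0=0$. Indeed, $r^nf\Phi_0'=-(n^2-1)f$ and
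\[
(f/P^2)'=(n-1)r^{-n}\Phi_0/2P^3.
\]
It is smooth at $r=1$ and has exactly one zero. The essential spectrum of $\cK$ is $[0,\infty)$. By Section~\ref{sec:sturm}, $\cK$ has exactly one negative eigenvalue $-k_*^2$. By the same theorem, the regular solution of $\cK\Phi=-k^2\Phi$ has one zero if $k<k_*$, and none if $k\geq k_*$.

Now set $\Omega=0$ in \eqref{eq:three}--\eqref{eq:master}, and let $\Psi$ be the solution of \eqref{eq:master} that is smooth at $r=1$ with $\Psi(1)=1$. The number of negative eigenvalues of $\mathcal A_k$ equals the number of zeros of $\Psi$. Define its Darboux transform $\Phi$ by \eqref{eq:three}, that is,
\[
\Phi=\frac PD\Psi+\frac{n(n+1)r^nf}{D^2}\fd\Psi.
\]
Then $\Phi$ is smooth at $r=1$ and $\Phi(1)>0$. Eliminating $y$ from \eqref{eq:system} shows that $x$ solves \eqref{eq:y} with $\Omega=0$ and $q=r^n/P^2$. By \eqref{eq:conj}, this is the equation $\cK\Phi=-k^2\Phi$.

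It remains to compare the zeros of $x$ and $y$. By \eqref{eq:system},
\[
xy'-yx'=(Dx-Py)^2/W\geq0.
\]
So the polar angle of $(x,y)$ is nondecreasing, and it has positive derivative on the coordinate axes. It starts in $(0,\pi/2)$.

If $k\geq k_*$, then $x$ has no zero. The angle stays below $\pi/2$, and $y$ has no zero.

If $k<k_*$, then $x$ has exactly one zero $r_1$. The angle stays below $3\pi/2$, so $y$ has at most one zero. Suppose that it has none. Then $x<0<y$ on $(r_1,\infty)$, and $x$ is decreasing there by \eqref{eq:system}. Hence $y'\leq D^2x/W\leq-cr^{n+2}$ for large $r$, with $c>0$. This contradicts $y>0$.

Thus $\mathcal A_k$ has exactly one negative eigenvalue $-\Omega_*(k)^2$, counted with multiplicity, if $k<k_*$. It has none if $k\geq k_*$. Lemma~\ref{lem:bij} completes the proof.
\end{proof}

\begin{remark}\label{rem:bounds}
If $k^2\geq\frac{(n-1)(n+2)}2$, then $D\geq n^2-1$, so $\mathcal A_k\geq0$. For the lower bound on $k_*$, test the form of $\mathcal A_k$ with $\Psi=1$, cut off logarithmically at both ends. The limiting value is
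\[
\frac1{n+1}\Big(\frac1{D(1)}-\frac{n^2-1}{2D(1)^2}\Big),
\]
which is negative when $k^2<\frac{n-1}2$.
\end{remark}

\appendix
\section{Curvature computations}\label{app}
\subsection{The Lichnerowicz form}\label{app:Q}
In the notation of Section~\ref{sec:darboux}, the vector $\partial_\rho$ acts on the frame components of $h$ by ordinary differentiation. The other nonzero components of $\nabla h$ are
\begin{gather*}
(\nabla_\tau h)_{\tau\rho}=a(B-A),\qquad(\nabla_\tau h)_{\tau j}=aw_j,\qquad r(\nabla_ih)_{\tau\tau}=\sn_iA,\\
r(\nabla_ih)_{\rho\rho}=\sn_iB-2Nw_i,\qquad r(\nabla_ih)_{\rho j}=\sn_iw_j+N(X\delta_{ij}-\chi_{ij}),\\
r(\nabla_ih)_{jl}=\delta_{jl}\sn_iC+\sn_i\chi_{jl}+N(\delta_{ij}w_l+\delta_{il}w_j).
\end{gather*}
The curvature operator is diagonal in this frame. With $\mu=s/r^2$, the sectional curvatures are
\[
K_{\tau\rho}=n\kappa\mu,\qquad K_{\tau j}=K_{\rho j}=-\kappa\mu,\qquad K_{ij}=\mu.
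\]
Therefore
\[
-2\langle\mathring Rh,h\rangle=-2n(n-1)\mu(A-C)X-2(n-1)\mu|w|^2+2\mu|\chi|^2.
\]
For trace-free $h$ we have $B=\frac{nX-A}{n+1}$ and $C=-\frac{A+X}{n+1}$. Hence
\[
A^2+B^2+nC^2=\tfrac{n+2}{n+1}A^2+\tfrac n{n+1}X^2.
\]
Summing the squares and integrating the cross terms by parts on $\bS^n$ gives \eqref{eq:Q}.

\subsection{The spherically symmetric equations}\label{app:sym}
Let $H$ be the part of \eqref{eq:ansatz} tangent to the Schwarzschild factor. The slices of constant $z$ have second fundamental form $\frac{ik}2H$. Thus $\delta G_{zt}=\delta G_{zr}=0$ is the Codazzi equation $\dv H=d\tr H$. Its $t$- and $r$-components are \eqref{eq:E1} and \eqref{eq:E2}. In ingoing coordinates, with $\partial_r$ taken at fixed $v$, its $r$-component reads
\begin{equation}\label{eq:ingoing}
\Big(\Omega+\frac Pr\Big)H_{rr}=\partial_rH_{vr}-\frac nrH_{vr}.
\end{equation}

To first order, the slices of constant $r$ have scalar curvature
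\[
\frac{n(n-1)}{r^2}+\frac{2(k^2\alpha+\Omega^2Z)}f.
\]
Their second fundamental form $K$ is given by
\begin{gather*}
K^t{}_t=a\Big(1-\frac\beta f\Big)+N\Big(\Big(\frac\alpha f\Big)'+\frac{\Omega^2J}{f^2}\Big),\qquad K^z{}_z=NZ',\\
K^i{}_j=b\Big(1-\frac\beta f\Big)\delta^i_j,\qquad K_{tz}=-\frac{ik\Omega J}{2N}.
\end{gather*}
The $t$-component of their Codazzi equation is \eqref{eq:E3}. The Gauss equation, which equates $(\tr K)^2-|K|^2$ with the scalar curvature, is \eqref{eq:E4}. These two equations state that $\delta G_{rt}=\delta G_{rr}=0$.

The other equations follow from the linearized Bianchi identity. Its $z$-component gives $ik\,\delta G_{zz}=0$, and its $t$-component gives $\Omega\,\delta G_{tt}=0$. Its $r$-component then shows that the spherical part of $\delta G$ vanishes.

\end{document}
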